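# Subspace Methods for Distribution-Free Learning of Smoothed Neural Networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a polynomial-time algorithm that learns neural networks with randomly perturbed parameters under an arbitrary distribution on Boolean or finite-precision inputs. Existing polynomial-time guarantees for wide ReLU networks restrict the input distribution, and hardness results had suggested that this is unavoidable even for random weights. We show that it is avoidable when the labels are exact, or accurate to polynomially many bits. The guarantee covers one-hidden-layer ReLU networks and leaky ReLU networks of any fixed depth, at any polynomial width. For ReLU networks of any fixed depth, it covers every input that does not switch off an entire hidden layer. Removing this exception would yield a polynomial-time learner for DNF formulas. The algorithm treats the labels as a single snapshot of a rank-defective sparse recovery problem. It augments the signal subspace to the span of all active atoms by lattice reduction, and then predicts the activation pattern one layer at a time by semidefinite programming. The analysis gives a polynomial mistake bound even when the inputs are chosen by an adversary who knows the network.

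**Index Terms.** Neural networks, smoothed analysis, distribution-free learning, subspace augmentation, lattice reduction, mistake bounds.

## I. Introduction

Learning a neural network from examples is a basic problem of computational learning theory. In the worst case, it is hard under cryptographic and average-case assumptions already for one hidden layer [1], [2], even when the labels are exact and the inputs are uniform on the hypercube [3]. The networks in these reductions have carefully arranged weights. Smoothed analysis [4] asks whether the difficulty survives a small random perturbation of the weights.

Efficient algorithms have relied on assumptions about the inputs. Ge *et al.* [5] treat one hidden layer with vector outputs and symmetric input distributions. Awasthi *et al.* [6] learn smoothed one-hidden-layer ReLU networks of polynomial width under Gaussian inputs. Recent work removes all conditioning assumptions for positive combinations of ReLUs, again under Gaussian inputs [7], [8]. For deeper networks, the Gaussian algorithm of [9] takes time exponential in the network size. Kernel methods [10] need no distributional assumption, but their cost is exponential in the inverse accuracy.

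There is also evidence that random weights alone do not help. Daniely and Vardi [11] proved that one-hidden-layer networks with random weights and a clipped output are hard to learn distribution-free. They left open whether the clipping can be removed. Daniely, Srebro, and Vardi [12] proved hardness for smoothed networks with a ReLU at the output. These results have been read as showing that efficient learning requires assumptions on both the weights and the inputs. To our knowledge, distribution-free learnability of smoothed networks with a linear output has remained open, even for one hidden layer and Boolean inputs.

We resolve this problem for finite-precision inputs and exact labels. Our first result is that smoothed one-hidden-layer ReLU networks, and smoothed leaky ReLU networks of any fixed depth, are learnable in polynomial time under every input distribution. The running time is only polylogarithmic in the inverse size of the perturbation. Our second result identifies the obstruction for deeper ReLU networks. They are learnable on all inputs that leave at least one unit active in every hidden layer, and the remaining inputs are as hard as DNF formulas. We also show that the networks of [11] with continuous weights become learnable on finite-precision inputs once the clipping is removed.

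Our first step resembles the subspace augmentation principle of Lee, Bresler, and Junge [13], found independently by Kim, Lee, and Ye [14]. When measurements span too small a subspace for MUSIC [15], one enlarges that subspace to the span of all active atoms and then proceeds as in the full rank case. In our problem the measured subspace has dimension one. We enlarge it using integer relations among the labels, as in the orthogonal lattice method of Nguyen and Stern [16].

The augmented subspace does not by itself give a predictor. It reveals the features of an example only in an unknown basis, and only after the label has been seen. The main new ingredient is an online method that predicts these features without identifying any hidden unit.

Sections II and III fix the notation and the model. Section IV develops the augmentation step, and Section V presents the learner. Section VI introduces the nondegeneracy condition under which Section VII states the guarantees. Section VIII discusses related results and limitations. The proofs are in the Appendix.

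## II. Notation

We write $[n]=\{1,\dots,n\}$. Standard basis vectors are denoted by $e_i$, the all-ones vector by $\mathbf 1$, and the range of a matrix $A$ by $\mathcal R(A)$. For $x\in\mathbb R^n$, let $\bar x=(x,1)$.

For vectors, matrices, and tensors, $\langle\cdot,\cdot\rangle$ is the entrywise inner product and $\|\cdot\|$ is the associated norm. The spectral norm is $\|\cdot\|_{\rm op}$. The space of real symmetric $d\times d$ matrices is $\mathbb S^d$, with semidefinite order $\succeq$.

For an ellipsoid $E$ with center $w$, let $\omega(E,g)=\max_{w'\in E}\langle g,w'-w\rangle$. Running time means bit complexity, and every polynomial bound has absolute constant degree.

## III. Problem Statement

Consider a fully connected network with $L\ge1$ hidden layers of widths $k_1,\dots,k_L$. Put $k_0=n$ and $k_{L+1}=1$. The network computes

$$
h^0=x,\qquad \ell^m=W^mh^{m-1}+\beta^m,\qquad h^m=\max(\ell^m,\alpha\ell^m),\qquad f(x)=\ell^{L+1}.
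$$

The slope $\alpha\in[0,1)$ is rational. It is zero for the ReLU and positive for the leaky ReLU. For a unit $v=(m,i)$, we write $\ell_v(x)=\ell^m_i$.

Let $b\ge1$ be an integer such that the denominator $q$ of $\alpha$ is at most $2^b$. The input domain $\mathcal X$ consists of all $x\in\mathbb Q^n$ with $\|x\|_\infty\le2^b$ whose coordinates have a common denominator at most $2^b$. It contains the hypercube. Define

$$
s=\sum_{j=0}^{L+1}\prod_{m=j}^{L}k_m,\qquad H=2^{2bs},\qquad V=(4sH)^s. \tag{3.1}
$$

For fixed depth, $s$ is polynomial in $n$ and the widths. It is at least each of $L+2$, $n+1$, and the number of hidden units.

The learner knows the architecture, $\alpha$, and $b$. In each round it receives $x\in\mathcal X$, predicts $\hat y$, and then receives a label $y$. The inputs may depend arbitrarily on the network and on the past.

The algorithms have a parameter $\gamma$ with $1/\gamma\in\mathbb N$. We assume that $y$ is an integer multiple of $\eta$ and that

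$$
|y-f(x)|\le\eta,\qquad \eta=\gamma/V^2. \tag{3.2}
$$

Exact labels are brought to this form by rounding.

**Definition III.1.** An input $x$ is *dead* if $\alpha=0$, $L\ge2$, and $h^m(x)=0$ for some $m\in[L]$. Otherwise it is *live*.

In particular, every input is live if $L=1$ or $\alpha>0$.

## IV. Subspace Augmentation Revisited

### A. A Network as a Sparse Signal

We use the standard expansion of a network over its paths (see, e.g., [17]). Define the *multipliers*

$$
\mu_{0,i}(x)=x_i,\qquad
\mu_{m,i}(x)=\begin{cases}1,&\ell^m_i>0,\\ \alpha,&\ell^m_i\le0,\end{cases}\quad m\in[L].
$$

A *prefix* of a unit $v=(m,i_m)$ is a tuple $\rho=(i_j,\dots,i_{m-1})$, where $0\le j\le m$ and $i_t\in[k_t]$. It is empty when $j=m$. With the convention $\beta^0=\mathbf 1$, put

$$
\phi_\rho(x)=\prod_{t=j}^{m-1}\mu_{t,i_t}(x),\qquad
\theta_{\rho,v}=\beta^j_{i_j}\prod_{t=j+1}^{m}W^t_{i_ti_{t-1}}.
$$

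Induction on $m$ gives

$$
\ell_v(x)=\sum_\rho\theta_{\rho,v}\,\phi_\rho(x). \tag{4.1}
$$

The prefixes of the output unit are called *paths*. The path $(i_j,\dots,i_L)$ has *level* $j$, and $\Pi_j$ denotes the set of paths of that level. Thus $\Pi_{L+1}=\{\emptyset\}$, and there are $s$ paths in total. At the output, (4.1) reads

$$
f(x)=\langle\theta,\phi(x)\rangle,\qquad \theta,\phi(x)\in\mathbb R^s,\qquad \phi_\emptyset(x)=1. \tag{4.2}
$$

The entries of $\theta$ are distinct multilinear monomials of degree at most $L+1$ in the parameters. The features $\phi(x)$ are rational. Given at most $s+1$ inputs $x_t$, let $D$ be $q^L$ times the product of their denominators. Since $2^bD\le2^{b(L+s+2)}\le H$, we have

$$
D\le H,\qquad D\phi(x_t)\in\mathbb Z^s,\qquad \|D\phi(x_t)\|_\infty\le H. \tag{4.3}
$$

Let $A$ be the matrix whose rows are the feature vectors of a sample. Its $s$ columns are atoms from an exponentially large dictionary indexed by activation patterns, as in [18]. The label vector $A\theta$ is a single snapshot. The signal subspace is therefore a line, whereas subspace methods need all of $\mathcal R(A)$.

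### B. Augmentation by Integer Relations

In [13], the missing dimensions come from a partial support found by a greedy algorithm. Here the dictionary is too large to scan, and we use arithmetic instead. If the entries of $\theta$ are linearly independent over $\mathbb Q$, then for every rational vector $u$,

$$
u^TA\theta=0\quad\Longleftrightarrow\quad u^TA=0.
$$

Hence $\mathcal R(A)$ is the smallest subspace with a rational basis that contains the snapshot. Algorithm 1 computes this augmented subspace one example at a time, using the LLL algorithm [19].

> **Algorithm 1: Augmentation test**
>
> **Input:** examples $(x_t,y_t)$, $t\in[d+1]$, with $\phi(x_1),\dots,\phi(x_d)$ linearly independent.
>
> 1. Apply LLL to the lattice $\{(u,\ \eta^{-1}\sum_tu_ty_t):u\in\mathbb Z^{d+1}\}$.
> 2. If the first reduced vector has norm greater than $V$, return "independent."
> 3. Otherwise, let $u$ be its first $d+1$ coordinates and return $z=-(u_1,\dots,u_d)/u_{d+1}$.

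We call the first $d$ examples the *basis* and write $\Phi=[\phi(x_1),\dots,\phi(x_d)]$. The returned vector will satisfy $\phi(x_{d+1})=\Phi z$. The matrix $\Phi$ itself remains unknown to the learner.

## V. Subspace-Augmented Learning

### A. Noise Subspaces of Partial Activation Patterns

Write a path of level $m\le L$ as $i\tau$, where $i\in[k_m]$ and $\tau\in\Pi_{m+1}$. Define

$$
\nu_{i\tau}(x)=e_{i\tau}-\mu_{m,i}(x)\,e_\tau,\qquad
N_j(x)=\sum_{m=0}^{j}\sum_{\pi\in\Pi_m}\nu_\pi(x)\nu_\pi(x)^T. \tag{5.1}
$$

Every $\nu_\pi(x)$ is orthogonal to $\phi(x)$. In the language of MUSIC, the range of $N_j(x)$ is the part of the noise subspace determined by $x$ and the activations of the first $j$ layers. The kernel of $N_L(x)$ is the line spanned by $\phi(x)$.

The learner has $L$ stages. Stage $j$ seeks $Z_j\succ0$ such that $\Phi Z_j\Phi^T$ is nearly orthogonal to $N_j(x)$ and still dominates a multiple of $\phi(x)\phi(x)^T$. Such a matrix serves as a partial support: it carries enough information to determine the activations of the next layer.

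### B. A Semidefinite Step

A tensor $G\in\mathbb R^{d\times d}\otimes\mathbb R^{d\times d}$ defines a linear operator $\mathcal B_G$ on $\mathbb S^d$ by

$$
\langle\mathcal B_G(Y),Z\rangle=\langle G,\ Y\otimes Z-Z\otimes Y\rangle. \tag{5.2}
$$

This operator is skew-adjoint. For $P,Q\in\mathbb S^d$, it satisfies

$$
\mathcal B_{P\otimes Q}(Y)=\langle P,Y\rangle Q-\langle Q,Y\rangle P. \tag{5.3}
$$

Define

$$
\mathcal F(G)=\{Z\succ0:\ \operatorname{tr}Z\le2d,\quad Z^{-1}\preceq2I+\mathcal B_G(Z)\}. \tag{5.4}
$$

**Proposition V.1.** For every rational $G$, a rational point of $\mathcal F(G)$ can be found in polynomial time. Its bit length is polynomial in $d$ and $\log(2+\|G\|)$.

*Proof:* Appendix B.

**Remark V.2.** Skew-adjointness makes prediction possible. The constraint in (5.4) is imposed before $z$ is known. Nevertheless, it bounds $\langle\mathcal B_G(zz^T),Z\rangle$ from above for every $z$.

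### C. The Learner

Stage $j$ receives the context $c_j=(\bar x\otimes\bar x,\,Z_{j-1})$ and uses a tensor that is linear in it. We parametrize this linear map by $w\in\mathbb R^p$, where $p=((n+1)^2+d^2)d^4\le2s^6$. Specifically, $G(w,c)$ is defined by $\langle G(w,c),U\rangle=\langle w,c\otimes U\rangle$ for all $U$.

We use the following constants, all of polynomial bit length:

$$
K=14s^6V^2,\quad
\Lambda=\Big(\frac{2s^2H^5K}{\gamma}\Big)^2,\quad
\kappa=\frac{2KH^8}{\gamma},\quad
R=9\Lambda\kappa(sH)^{10},\quad
r=\frac1{6s^2H^2}. \tag{5.5}
$$

Each stage searches for its parameter by the shallow-cut ellipsoid method with radii $R$ and $r$, as stated in Lemma A.2.

> **Algorithm 2: Subspace-augmented learner**
>
> **State:** a basis, initially empty, with label vector $\mathbf y\in\mathbb Q^d$, and ellipsoids $E_1,\dots,E_L\subset\mathbb R^p$ with centers $w_1,\dots,w_L$.
>
> **Prediction on $x$:**
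>
> 1. If $d=0$, predict $0$. Otherwise, set $Z_0=0$ and continue.
> 2. For $j=1,\dots,L$, form $c_j$ and compute $Z_j\in\mathcal F(G(w_j,c_j))$.
> 3. Predict $\hat y=\mathbf y^TZ_L\mathbf 1\,/\,\mathbf 1^TZ_L\mathbf 1$.
>
> **Update on $(x,y)$:**
>
> 4. If $d=0$ or Algorithm 1 returns "independent," append $(x,y)$ to the basis. Reset every $E_j$ to the ball of radius $R$ about the origin in the new dimension, and end the round.
> 5. Otherwise, with the returned $z$, put
> $$g_j=\frac{c_j\otimes(zz^T\otimes Z_j-Z_j\otimes zz^T)}{2\|z\|^2}.$$
> 6. If $\omega(E_j,g_j)>2(p+1)$ for some $j$, take the smallest such $j$ and apply a shallow cut to $E_j$ with $g_j$.

Only the first eligible stage is updated in Step 6. The earlier stages are then known to be accurate, which makes the cut valid.

### D. Sequences Containing Dead Inputs

A dead input can produce an invalid cut. When $\alpha=0$ and $L\ge2$, we therefore add a filter. Here $M$ is the bound of Theorem VII.5.

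> **Algorithm 3: Filtered learner**
>
> **State:** a table of examples, initially empty, and a copy of Algorithm 2.
>
> 1. If $x$ is in the table, predict its stored label and end the round. Otherwise, predict with the copy.
> 2. If $|\hat y-y|>2\gamma$ and $y$ differs from every stored label by more than $2\eta$, store $(x,y)$ and pass it to the copy for an update.
> 3. Once the copy has received $M+1$ examples, replace it by a fresh copy, keeping the table.

A call to the copy is aborted if it fails or exceeds the time bound of Theorem VII.5. An aborted call predicts $0$ or leaves the state unchanged.

## VI. Path Nondegeneracy

### A. A Deterministic Condition

The guarantees depend on a quantitative form of linear independence over $\mathbb Q$.

**Definition VI.1.** A network is *$\gamma$-nondegenerate* if its parameters have magnitude at most $2^b$ and

$$
|\langle a,\theta\rangle|\ge\gamma\qquad\text{for all }a\in\mathbb Z^s\setminus\{0\}\text{ with }\|a\|_\infty\le V^2. \tag{6.1}
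$$

The condition does not involve the input distribution. It also provides a margin at every hidden unit.

**Proposition VI.2.** In a $\gamma$-nondegenerate network, $|\ell_v(x)|\ge\gamma/H^2$ for every hidden unit $v$ and every $x\in\mathcal X$.

*Proof:* Appendix C.

### B. Smoothed Networks

For $\sigma\in(0,1/2]$, call a random network *$\sigma$-smoothed* if its parameters are independent and have densities bounded by $1/\sigma$. An arbitrary network with independent $\mathcal N(0,\sigma^2)$ noise added to each parameter is an example.

**Proposition VI.3.** Let $\delta\in(0,1)$ and

$$
t=\frac{\delta\sigma}{2(L+1)(2V^2+1)^s}.
$$

If $\gamma\le t^{L+1}$, then a $\sigma$-smoothed network satisfies (6.1) with probability at least $1-\delta$.

*Proof:* Appendix D.

**Remark VI.4.** The proof uses only that each independent parameter lies in any given interval of length $2t$ with probability at most $2t/\sigma$. Perturbations with polynomially many random bits therefore suffice.

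## VII. Performance Guarantees

In Sections VII-A to VII-C, the network is $\gamma$-nondegenerate and the labels satisfy (3.2).

### A. Subspace Augmentation

**Proposition VII.1.** Algorithm 1 returns "independent" if and only if $\phi(x_{d+1})\notin\mathcal R(\Phi)$. Otherwise, its output satisfies

$$
\phi(x_{d+1})=\Phi z,\qquad \mathbf 1^Tz=1,\qquad \|z\|\le V.
$$

*Proof:* Appendix E.

### B. One Stage with a Given Partial Pattern

**Definition VII.2.** A positive semidefinite $Z\in\mathbb S^d$ is *$j$-accurate* for $x$ if $Y=\Phi Z\Phi^T$ satisfies

$$
Y\succeq\phi(x)\phi(x)^T/K,\qquad \langle N_j(x),Y\rangle\le K/\Lambda.
$$

For a unit $v$ in layer $m$, define

$$
C_v=\sum_{\tau\in\Pi_m}\sum_\rho\theta_{\rho,v}\,e_{\rho\tau}e_\tau^T,\qquad
T_m(Y)=\sum_{\tau\in\Pi_m}Y_{\tau\tau},
$$

where $\rho$ ranges over the prefixes of $v$ and $\rho\tau$ denotes concatenation. The matrix $C_v$ does not depend on $x$. It reads the preactivation of $v$ from an accurate matrix.

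**Proposition VII.3.** Let $x$ be live, let $Z$ be $j$-accurate for $x$, and let $Y=\Phi Z\Phi^T$. For every unit $v$ in a layer $m$ with $2\le m\le j+1$,

$$
T_m(Y)\ge\frac1{KH^2},\qquad
\left|\frac{\langle C_v,Y\rangle}{T_m(Y)}-\ell_v(x)\right|\le\frac{\gamma}{2H^2}.
$$

*Proof:* Appendix F.

Consequently, each stage has one parameter vector that works for all live inputs whose features lie in the span of the basis.

**Proposition VII.4.** For each basis and each $j\in[L]$, there is $w_j^*\in\mathbb R^p$ with $\|w_j^*\|\le R-1$ and the following property. Let $x$ be live, with $\phi(x)=\Phi z$. If $j=1$, or if $Z_{j-1}$ is $(j-1)$-accurate for $x$, then

$$
\mathcal B_{G(w_j^*,c_j)}(zz^T)\succeq\Lambda\,\Phi^TN_j(x)\Phi. \tag{7.1}
$$

*Proof:* Appendix G.

### C. The Complete Learner

**Theorem VII.5 (Live inputs).** There is a computable bound $M=\operatorname{poly}(s,b,\log(1/\gamma))$ such that, on every sequence of live inputs, Algorithm 2 satisfies $|\hat y-f(x)|\le\gamma$ in all but at most $M$ rounds. Each round takes time $\operatorname{poly}(s,b,\log(1/\gamma))$.

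*Proof:* Appendix H.

**Theorem VII.6 (Arbitrary inputs).** Let $\alpha=0$ and $L\ge2$. On every input sequence, Algorithm 3 has at most $(L+1)(M+1)$ rounds in which $x$ is live and $|\hat y-f(x)|>3\gamma$. Each round takes time $\operatorname{poly}(s,b,\log(1/\gamma))$.

*Proof:* Appendix I.

### D. Implications for Smoothed Networks

Combining these theorems with Proposition VI.3 gives the main result.

**Theorem VII.7 (Smoothed networks).** Let $\epsilon,\delta,\sigma\in(0,1/2]$. Consider a $\sigma$-smoothed network whose parameters all have magnitude at most $2^b$ with probability at least $1-\delta$. There is a deterministic online learner with the following property. With probability at least $1-2\delta$ over the network, simultaneously for all input sequences from $\mathcal X$, each of the following is at most $\operatorname{poly}\big(s,b,\log\frac1{\epsilon\delta\sigma}\big)$:

1. the number of rounds in which $x$ is live and $|\hat y-f(x)|>\epsilon$;
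2. the time per round;
3. the number of bits required of each label.

**Corollary VII.8 (Distribution-free learning).** Under the same assumptions, let $\mathcal D$ be any distribution on $\mathcal X$, possibly depending on the network. From independent examples, in time $\operatorname{poly}(s,b,1/\epsilon,1/\delta,\log(1/\sigma))$, one can compute a polynomial-time evaluable hypothesis $\hat f$ such that, with probability at least $1-3\delta$,

$$
\mathbb P_{x\sim\mathcal D}\big(x\text{ is live and }|\hat f(x)-f(x)|>\epsilon\big)\le\epsilon.
$$

The next corollary treats the architecture of [11] without clipping. It has no biases, and its output weights are not random.

**Corollary VII.9.** Let $n\ge2$ and $f(x)=\sum_{i=1}^k\max(0,(Wx)_i)$, where the entries of $W$ satisfy the assumptions of Theorem VII.7. For integer inputs with $\|x\|_\infty\le2^b$, the conclusions of Theorem VII.7 and Corollary VII.8 hold for a randomized learner, with $s=O(nk)$ and every input live.

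*Proofs:* Appendix J.

**Remark VII.10.** Suppose that all inputs are live and $|f|\le F$. Truncating $\hat f$ to $[-F,F]$ gives mean squared error at most $\epsilon^2+4F^2\epsilon$. For fixed depth, Boolean inputs, and polynomially bounded parameters, $F$ is polynomial. The learner is then efficient in the squared-loss smoothed model of [12].

## VIII. Discussion

### A. Comparison to the Hardness Results

A ReLU at the output, as in [12], is in our notation a last hidden layer of width one. When it is inactive, the label contains no trace of the perturbations in earlier layers. The following simple version of the argument in [12] shows that dead inputs must be excluded.

**Proposition VIII.1.** Suppose that, for $\alpha=0$ and $L=2$, some algorithm achieves the guarantee of Corollary VII.8 with errors on dead inputs also counted. Then DNF formulas are PAC learnable in polynomial time.

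*Proof:* Appendix K.

Such a DNF learner would contradict the random $K$-SAT assumption of [2]. For fixed depth, finite-precision inputs, and exact labels, dead inputs thus account for all the hardness of smoothed networks. Any positive slope of polynomial bit length removes it.

### B. Comparison to Lattice and Cutting-Plane Methods

Algorithm 1 is a real-valued form of the first step of the Nguyen–Stern algorithm for hidden subset sums [16]. The second step of that algorithm, and its improvement by Coron and Gini [20], recover hidden binary vectors under a randomness assumption. Activation patterns under an arbitrary distribution need not satisfy such an assumption, so our learner avoids recovering them. Lattice reduction has also been used for regression with discrete coefficients [21] and for a single periodic neuron under Gaussian inputs [22].

Mistake bounds from the ellipsoid method go back to Maass and Turán [23]. Cutting planes were used in [24] to predict optimizers of an unknown linear objective over known feasible sets. The equation behind Proposition V.1 is a central path equation for a monotone semidefinite complementarity problem [25]. What we add is the construction in Propositions VII.3 and VII.4. It makes these tools applicable to a network observed in an unknown basis and lets them compose across layers.

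### C. Limitations

The algorithm uses the low-order digits of the labels. If adversarial label errors could be as large as the effect of the perturbation, they could undo it and restore worst-case hardness. We do not determine the least sufficient precision.

The perturbation must also have finer precision than the inputs. In particular, the question of [11] is answered here for finite-precision inputs and continuous weights, and not for arbitrary real inputs or Bernoulli weights.

Finally, the hypothesis is not itself a network, $s$ grows exponentially with the depth, and the polynomial bounds are too large for practical use.

## Appendix

### A. Lemmata

**Lemma A.1** ([19]). Given a basis of an integer lattice of rank $d+1$, LLL runs in polynomial time. The first reduced vector has norm at most $2^{d/2}$ times that of any nonzero lattice vector.

**Lemma A.2** ([26, Sections 3.2 and 3.3]). Let $0<r<1<R$ be rational.

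(i) Suppose a closed convex set in $\mathbb R^p$ lies in the ball of radius $R$ about the origin, contains a ball of radius $r$, and has an exact separation oracle. Then a rational point of the set can be found in oracle-polynomial time. Its bit length is $\operatorname{poly}(p,\log(R/r))$.

(ii) For $p\ge2$, the shallow-cut method starts from the ball of radius $R$ about the origin. Given a rational $g\ne0$, it replaces the current ellipsoid $E$, with center $w$, by an ellipsoid containing

$$
\{w'\in E:\ \langle g,w'-w\rangle\ge-\omega(E,g)/(p+1)\}.
$$

After $\operatorname{poly}(p,\log(R/r))$ steps, the volume is less than that of a ball of radius $r$. During these steps, the ellipsoids have rational descriptions of length $\operatorname{poly}(p,\log(R/r))$, and each step takes polynomial time.

**Lemma A.3.** Let $0<t\le1$. Let $X_1,X_2,\dots$ be independent, each lying in any given interval of length $2t$ with probability at most $2t/\sigma$. If $P$ is a nonzero multilinear polynomial of degree $k$ with integer coefficients, then

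$$
\mathbb P(|P(X)|<t^k)\le2kt/\sigma.
$$

*Proof:* The claim is immediate for $k=0$. Otherwise, choose a variable $X_i$ in a monomial of degree $k$ and write $P=X_iP_1+P_0$. Here $P_0,P_1$ do not involve $X_i$, and $P_1$ is nonzero of degree $k-1$. By induction, $|P_1|<t^{k-1}$ has probability at most $2(k-1)t/\sigma$. Condition on values of the other variables for which $|P_1|\ge t^{k-1}$. The event $|P|<t^k$ then confines $X_i$ to an interval of length at most $2t$. ∎

**Lemma A.4.** Let $\Gamma_m(x)=\sum_{\tau\in\Pi_m}\phi_\tau(x)^2$. If $x$ is live, then $\Gamma_m(x)\ge H^{-2}$ for $2\le m\le L+1$.

*Proof:* We have $\Gamma_{L+1}=1$, which settles $L=1$. If $\alpha>0$, every $\tau\in\Pi_m$ has $\phi_\tau\ge q^{-L}\ge1/H$. If $\alpha=0$ and $L\ge2$, every hidden layer has an active unit, so some $\tau\in\Pi_m$ has $\phi_\tau=1$. ∎

### B. Proof of Proposition V.1

Write $\mathcal B=\mathcal B_G$ and $\Omega=\{Z\succeq0:\operatorname{tr}Z=d\}$. For $Z\in\Omega$, the function

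$$
\lambda\mapsto\operatorname{tr}\big[(\lambda I+\mathcal B(Z))^{-1}\big]
$$

has negative derivative and decreases from $\infty$ to $0$ on $\lambda>-\lambda_{\min}(\mathcal B(Z))$. It equals $d$ at a unique point $\lambda(Z)$, which depends continuously on $Z$.

By Brouwer's theorem, the map $Z\mapsto(\lambda(Z)I+\mathcal B(Z))^{-1}$ has a fixed point $Z_*\in\Omega$, and $Z_*\succ0$. Take the inner product of $Z_*^{-1}=\lambda(Z_*)I+\mathcal B(Z_*)$ with $Z_*$. Skew-adjointness gives $d=\lambda(Z_*)d$, so

$$
Z_*^{-1}=I+\mathcal B(Z_*).
$$

Put $\zeta=1+2d\|G\|$. Since $\|\mathcal B(Y)\|\le2\|G\|\|Y\|$, we have $\|Z_*^{-1}\|_{\rm op}\le\zeta$. Let $Z=Z_*+\Delta$, where $\Delta\in\mathbb S^d$ and $\|\Delta\|\le1/(4\zeta^2)$. Then $Z\succeq I/(2\zeta)$, $\operatorname{tr}Z\le2d$, and

$$
\|Z^{-1}-Z_*^{-1}\|_{\rm op}\le2\zeta^2\|\Delta\|\le\tfrac12,\qquad \|\mathcal B(\Delta)\|\le\tfrac14.
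$$

It follows that $Z^{-1}\preceq\frac32I+\mathcal B(Z_*)\preceq2I+\mathcal B(Z)$. Thus $\mathcal F(G)$ contains a ball of radius $1/(4\zeta^2)$. It lies in the ball of radius $2d$ about the origin.

By the Schur complement criterion, $\mathcal F(G)$ is the closed convex set defined by

$$
\operatorname{tr}Z\le2d,\qquad
\begin{bmatrix}2I+\mathcal B(Z)&I\\ I&Z\end{bmatrix}\succeq0.
$$

The identity blocks force $Z$ to be nonsingular. Symmetric Gaussian elimination gives an exact polynomial-time separation oracle, so Lemma A.2(i) applies. ∎

### C. Proof of Proposition VI.2

Let $v=(m,i)$, and choose $\tau\in\Pi_m$ beginning with $i$. For every prefix $\rho$ of $v$, we have $\theta_{\rho\tau}=P\theta_{\rho,v}$. Here $P$ is the product of the weights along $\tau$ from $v$ to the output, so $|P|\le H$.

Let $D\le H$ be $q^L$ times the denominator of $x$, and put $a=D\sum_\rho\phi_\rho(x)e_{\rho\tau}$. This is an integer vector with $\|a\|_\infty\le H$ and $a_\tau=D\ne0$. By (4.1) and (6.1),

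$$
\gamma\le|\langle a,\theta\rangle|=D|P||\ell_v(x)|\le H^2|\ell_v(x)|. \qquad\blacksquare
$$

### D. Proof of Proposition VI.3

For each nonzero integer vector $a$, the expression $\langle a,\theta\rangle$ is a nonzero multilinear polynomial in the parameters. It has integer coefficients and degree at most $L+1$. Lemma A.3 gives

$$
\mathbb P\big(|\langle a,\theta\rangle|<t^{L+1}\big)\le2(L+1)t/\sigma.
$$

A union bound over at most $(2V^2+1)^s$ vectors finishes the proof. ∎

### E. Proof of Proposition VII.1

Since $d\le s$, we may choose $D$ as in (4.3) for $x_1,\dots,x_{d+1}$.

Suppose that $\phi(x_{d+1})\in\mathcal R(\Phi)$. The integer matrix with columns $D\phi(x_t)$ has rank $d$. The signed maximal minors of $d$ independent rows form a nonzero integer vector $u$ in its kernel. Hadamard's inequality gives $\|u\|_\infty\le(sH)^s$. Since $\sum_tu_tf(x_t)=0$, the corresponding lattice vector has norm at most

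$$
2\|u\|_1\le2(s+1)(sH)^s\le(2sH)^s,
$$

where we used $s\ge3$. By Lemma A.1, the first reduced vector has norm at most $V$.

Conversely, consider any nonzero lattice vector of norm at most $V$, with coefficients $u$. Then $\|u\|_1\le(s+1)V$ and $|\sum_tu_tf(x_t)|\le(s+2)V\eta$. The integer vector $a=D\sum_tu_t\phi(x_t)$ satisfies

$$
\|a\|_\infty\le(s+1)HV\le V^2,\qquad |\langle a,\theta\rangle|\le(s+2)HV\eta<\gamma.
$$

Hence $a=0$ by (6.1). Independence of the basis forces $u_{d+1}\ne0$. Therefore $\phi(x_{d+1})=\Phi z$ and $\|z\|\le V$. The coordinate indexed by $\emptyset$ gives $\mathbf 1^Tz=1$. ∎

### F. Proof of Proposition VII.3

Write $T=T_m(Y)$. Accuracy and Lemma A.4 give $T\ge\Gamma_m(x)/K\ge1/(KH^2)$. By (4.1),

$$
\langle C_v,Y\rangle-\ell_v(x)T
=\sum_{\tau,\rho}\theta_{\rho,v}\,\big(e_{\rho\tau}-\phi_\rho(x)e_\tau\big)^TYe_\tau. \tag{A.1}
$$

The paths $\rho\tau$ are distinct, so this sum has at most $s$ terms. Also $|\theta_{\rho,v}|\le H$.

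Fix $\rho$ and $\tau$. Let $\pi_0=\rho\tau,\pi_1,\dots,\pi_k=\tau$ be obtained by repeatedly deleting the first entry. Let $\mu^{(t)}$ be the multiplier of the first entry of $\pi_t$. Telescoping gives

$$
e_{\rho\tau}-\phi_\rho(x)e_\tau=\sum_{t=0}^{k-1}\mu^{(0)}\cdots\mu^{(t-1)}\,\nu_{\pi_t}(x).
$$

There are at most $s$ terms, and each coefficient has magnitude at most $H$. Each $\pi_t$ in the sum has level at most $m-1\le j$. The Cauchy–Schwarz inequality for $Y\succeq0$ therefore gives

$$
|\nu_{\pi_t}^TYe_\tau|\le\sqrt{\langle N_j(x),Y\rangle\,T}\le\sqrt{KT/\Lambda}.
$$

After division by $T$, the magnitude of (A.1) is at most

$$
s^2H^2\sqrt{\frac K{\Lambda T}}\le\frac{s^2H^3K}{\sqrt\Lambda}=\frac\gamma{2H^2}. \qquad\blacksquare
$$

### G. Proof of Proposition VII.4

For an $s\times s$ matrix $U$, write $\widetilde U=\Phi^TU\Phi$. For a hidden unit $v=(m,i)$, define

$$
Q_v^+=\sum_{\tau\in\Pi_{m+1}}(e_{i\tau}-e_\tau)(e_{i\tau}-e_\tau)^T,\qquad
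Q_v^-=\sum_{\tau\in\Pi_{m+1}}(e_{i\tau}-\alpha e_\tau)(e_{i\tau}-\alpha e_\tau)^T.
$$

Let $Q_v(x)$ be $Q_v^+$ if $\ell_v(x)>0$, and $Q_v^-$ otherwise. Throughout this proof, $v$ ranges over layers $1,\dots,j$. By (5.1),

$$
N_j(x)=N_0(x)+\sum_vQ_v(x).
$$

Put $\lambda_v=\ell_v(x)$ for units in layer 1, and $\lambda_v=\langle\widetilde C_v,Z_{j-1}\rangle$ for the other units. Define

$$
G^*=\Lambda\Big[\mathbf 1\mathbf 1^T\otimes\widetilde N_0(x)+\kappa\sum_v\lambda_v\,\widetilde Q_v^-\otimes\widetilde Q_v^+\Big]. \tag{A.2}
$$

The matrix $N_0(x)$ and the first-layer preactivations are linear in $\bar x\otimes\bar x$. The other $\lambda_v$ are linear in $Z_{j-1}$. Thus $G^*=G(w_j^*,c_j)$ for a vector $w_j^*$ depending only on the network, the basis, and $j$.

**Positivity.** We have $\mathbf 1^Tz=1$ and $N_0(x)\phi(x)=0$. By (5.3), the first term in the brackets contributes $\widetilde N_0(x)$ when the operator is applied to $zz^T$. For $v$ in layer $m$,

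$$
\langle\widetilde Q_v^-,zz^T\rangle=(\mu_v(x)-\alpha)^2\,\Gamma_{m+1}(x),\qquad
\langle\widetilde Q_v^+,zz^T\rangle=(\mu_v(x)-1)^2\,\Gamma_{m+1}(x).
$$

Propositions VI.2 and VII.3 show that $\lambda_v$ has the sign of $\ell_v(x)$ and that $|\lambda_v|\ge\gamma/(2KH^4)$. Applying (5.3) separately for $\mu_v=1$ and $\mu_v=\alpha$, we find that the term of $v$ contributes

$$
\kappa\,|\lambda_v|\,(1-\alpha)^2\,\Gamma_{m+1}(x)\,\widetilde Q_v(x).
$$

We have $1-\alpha\ge1/q\ge1/H$ and $\Gamma_{m+1}(x)\ge H^{-2}$. By (5.5), the scalar coefficient is at least $1$. Since $\widetilde Q_v(x)\succeq0$, summing proves (7.1).

**Norm.** Since $\|\Phi\|\le sH$, we have $\|\widetilde U\|\le s^2H^2\|U\|$. The matrix $N_0(x)$ is a sum of at most $4s$ terms, each a coordinate of $c_j$ times a matrix of norm one. The first term in the brackets of (A.2) thus has a coefficient tensor of norm at most $4s^4H^2$.

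There are at most $s$ units. For each, $\|\widetilde Q_v^\pm\|\le2s^3H^2$, and the linear functional $\lambda_v$ has norm at most $s^3H^3$. Consequently,

$$
\|w_j^*\|\le\Lambda\,(4s^4H^2+4\kappa s^{10}H^7)\le R-1. \qquad\blacksquare
$$

### H. Proof of Theorem VII.5

By Proposition VII.1, the basis features remain independent. The basis therefore grows at most $s$ times.

Fix a nonempty basis and the vectors $w_j^*$ of Proposition VII.4. We maintain the following invariant: *each $E_j$ contains the ball of radius $r$ about $w_j^*$.* It holds after a reset.

**One round.** Consider a round with $\phi(x)=\Phi z$. We examine the stages in increasing order. Suppose that $j=1$ or that $Z_{j-1}$ is $(j-1)$-accurate. By (5.4), skew-adjointness, and the definition of $g_j$,

$$
z^TZ_j^{-1}z\le2\|z\|^2-\big\langle\mathcal B_{G(w_j,c_j)}(zz^T),Z_j\big\rangle
=2\|z\|^2\big(1-\langle w_j,g_j\rangle\big).
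$$

By (7.1),

$$
\Lambda\langle N_j(x),\Phi Z_j\Phi^T\rangle\le2\|z\|^2\langle w_j^*,g_j\rangle.
$$

Adding these inequalities gives

$$
z^TZ_j^{-1}z+\Lambda\langle N_j(x),\Phi Z_j\Phi^T\rangle
\le2\|z\|^2\big(1+\langle w_j^*-w_j,g_j\rangle\big). \tag{A.3}
$$

Both terms on the left are nonnegative.

*Case 1: $\omega(E_j,g_j)\le2(p+1)$.* Since $w_j^*\in E_j$, the right side of (A.3) is at most $2V^2(2p+3)\le K$. The bound $z^TZ_j^{-1}z\le K$ implies $Z_j\succeq zz^T/K$, by Cauchy–Schwarz. Together with the bound on the second term, this shows that $Z_j$ is $j$-accurate. We continue to the next stage.

*Case 2: $\omega(E_j,g_j)>2(p+1)$.* This is the stage selected in Step 6. By (A.3), $\langle w_j^*-w_j,g_j\rangle\ge-1$. Moreover,

$$
\|g_j\|\le\|c_j\|\|Z_j\|\le(sH^2+2s)\cdot2s\le1/r.
$$

Every $w'$ within distance $r$ of $w_j^*$ therefore satisfies

$$
\langle g_j,w'-w_j\rangle\ge-2>-\omega(E_j,g_j)/(p+1).
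$$

By Lemma A.2(ii), the cut preserves the invariant.

**Number of updates.** The invariant and Lemma A.2(ii) bound the number of cuts per ellipsoid and per basis by some $M_0=\operatorname{poly}(s,\log(R/r))$. Thus at most $M=s(LM_0+1)$ rounds extend the basis or make a cut.

**Prediction error.** In every other round, Case 1 holds at all stages, so $Z_L$ is $L$-accurate. Put $Y=\Phi Z_L\Phi^T$. For the output unit $v$, we have $C_v=\theta e_\emptyset^T$. Since $\Phi^Te_\emptyset=\mathbf 1$,

$$
\langle C_v,Y\rangle=(\Phi^T\theta)^TZ_L\mathbf 1,\qquad
T_{L+1}(Y)=\mathbf 1^TZ_L\mathbf 1\ge1/K.
$$

Let $\xi=\mathbf y-\Phi^T\theta$, so that $\|\xi\|^2\le s\eta^2$. Proposition VII.3 and Cauchy–Schwarz give

$$
|\hat y-f(x)|\le\frac\gamma{2H^2}+\sqrt{\frac{\xi^TZ_L\xi}{\mathbf 1^TZ_L\mathbf 1}}
\le\frac\gamma2+s\eta\sqrt{2K}\le\frac\gamma2+\frac{6s^4\gamma}V\le\gamma.
$$

**Running time.** The ellipsoids have polynomial bit length, and $\|G(w_j,c_j)\|\le3sH^2\|w_j\|$. By Proposition V.1, the bit length of $Z_j$ has a polynomial bound independent of that of $Z_{j-1}$. Bit lengths therefore do not compound across stages or rounds. The comparison in Step 6 is rational after squaring. Lemmas A.1 and A.2 now give the time bound. ∎

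### I. Proof of Theorem VII.6

If $h^m(x)=0$, then $f(x)$ depends only on $m$. Two such inputs with the same $m$ have labels within $2\eta$ of each other. Hence at most $L$ dead examples are ever stored.

Prediction does not change the state of Algorithm 2. A copy therefore behaves as if it had seen only the examples passed to it. On each of these, its error exceeds $2\gamma-\eta\ge\gamma$. By Theorem VII.5, a copy that receives $M+1$ examples must have received a dead one. At most $L$ copies are discarded, so the table never has more than $(L+1)(M+1)$ entries.

Let $x$ be live and let $x'\ne x$. Choose $\tau\in\Pi_1$ with $\phi_\tau(x)=1$. If $\phi(x')=\phi(x)$, then $x_i'=\phi_{i\tau}(x')=\phi_{i\tau}(x)=x_i$ for all $i$, a contradiction. Applying (6.1) to $D(\phi(x)-\phi(x'))$ gives

$$
|f(x)-f(x')|\ge\gamma/H>4\eta.
$$

Thus the label of a live input outside the table differs from every stored label by more than $2\eta$. Such an input is either stored or predicted with error at most $2\gamma+\eta\le3\gamma$. Inputs in the table are predicted within $\eta$. This proves the mistake bound. The time bound follows from the size of the table and the limit on each call. ∎

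### J. Proofs of Theorem VII.7 and Its Corollaries

*Theorem VII.7.* With $t$ as in Proposition VI.3, take $1/\gamma=\lceil\max(3/\epsilon,\ t^{-(L+1)})\rceil$. Then

$$
\log(1/\gamma)=O\Big(Lbs^3+L\log\frac1{\epsilon\delta\sigma}\Big).
$$

The network is $\gamma$-nondegenerate with probability at least $1-2\delta$. On this event, apply Theorem VII.5 if $L=1$ or $\alpha>0$, and Theorem VII.6 otherwise. Since $|f|\le sH^2$, labels satisfying (3.2) have polynomial bit length. ∎

*Corollary VII.8.* Fix a network for which Theorem VII.7 holds, with mistake bound $M'$. Run the learner on $T=\lceil M'/(\epsilon\delta)\rceil$ independent examples. Output the predictor held at the start of a uniformly random round.

The example in each round is independent of that round's predictor. The expected error probability of the output on live inputs is therefore at most $M'/T\le\epsilon\delta$. Markov's inequality finishes the proof. ∎

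*Corollary VII.9.* Predict $0$ at $x=0$. Divide the other inputs into $2n$ classes according to the index $j$ and the sign of their first nonzero coordinate. Let $x'$ be $x/|x_j|$ with coordinate $j$ removed. It belongs to the domain $\mathcal X$ in dimension $n-1$.

Take $t$ as in Proposition VI.3, with $\delta/(2n)$ in place of $\delta$. The learner draws $\beta$ uniformly from $\{0,1/J,\dots,(J-1)/J\}$, where $J$ is a power of two with $1/t\le J<2/t$. An interval of length $2t$ contains $\beta$ with probability at most $3t\le2t/\sigma$.

Within one class, $f(x)/|x_j|+\beta$ is a one-hidden-layer network in $x'$. Its hidden biases are $\pm W_{ij}$, its output weights are $1$, and its output bias is $\beta$. The entries of its vector $\theta$ are, up to sign, the entries of $W$ together with $\beta$. These are independent, so the argument of Appendix D applies with degree one.

All $2n$ networks are therefore nondegenerate with probability at least $1-2\delta$. Run one copy of Algorithm 2 per class, with accuracy $\epsilon2^{-b}$, and undo the shift and scaling of its predictions. The conversion to distribution-free learning is the same as above. ∎

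### K. Proof of Proposition VIII.1

Let $F$ be a DNF formula with $k$ terms on $\{0,1\}^n$. Consider the ReLU network

$$
\ell_i^1=2-4\cdot\#\{\text{literals of term }i\text{ violated by }x\},\qquad
\ell^2=1-\sum_{i=1}^kh_i^1,\qquad f=h^2.
$$

Perturb every parameter independently and uniformly within $\pm1/(4(n+1))$. The resulting network is $\sigma$-smoothed with $\sigma=1/(2(n+1))$. Each parameter changes by at most $1/8$, and each $\ell_i^1$ by at most $1/4$.

If $F(x)=0$, the first layer vanishes and $f(x)=W^3\beta^2+\beta^3$, where superscripts denote layers. If $F(x)=1$, then $\ell^2\le\frac98-\frac78\cdot\frac74<0$ and $f(x)=\beta^3$. These two values differ by more than $3/4$.

Both values depend only on three parameters whose distribution is independent of $F$. A reduction can draw those parameters and convert examples of $F$ into examples of the smoothed network, to any requested precision. Thresholding a predictor of accuracy $\epsilon<1/3$ at the midpoint of the two values predicts $F$ with error probability at most $\epsilon$. ∎
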